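\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}

\def\C{{\mathbb C}}
\def\sph{{\widehat{\mathbb C}}}
\def\Rat{\mathrm{Rat}}
\def\Poly{\mathrm{Poly}}
\def\Crit{\mathrm{Crit}}
\def\dist{\mathrm{dist}}
\def\Card{\mathrm{Card}}

\title{Separation of postcritically finite parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how close two postcritically finite rational maps can be. In the first part, we show that, locally, non-conjugate maps with at most $n$ postcritical points are at least exponentially separated, flexible Latt\`es maps aside. Liouville's inequality only gives a doubly exponential bound. At every point of the support of the bifurcation measure, the optimal rate is twice the maximal Lyapunov exponent. For polynomials of degree $d$, the minimal distance is $d^{-4n+o(n)}$.

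In the second part, we prove that the minimal distance between two centers of period $n$ of the Mandelbrot set is asymptotic to $12\pi^2\,4^{-n}$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This article deals with the root separation problem in parameter spaces of rational maps. A rational map $f$ of degree $d\geq2$ is \emph{postcritically finite} (PCF) if the set $P(f):=\bigcup_{k\geq1}f^k(\Crit f)$ is finite. PCF parameters are the dynamical counterpart of roots of unity. The minimal distance between two roots of unity of bounded order is elementary to estimate. We ask for the minimal distance between two PCF parameters with at most $n$ postcritical points. The basic case is that of the centers of period $n$ of the Mandelbrot set, which are the roots of an integer polynomial of degree about $2^{n-1}$.

The global distribution of PCF parameters is well understood. Levin \cite{Le} proved that the centers equidistribute towards the harmonic measure of the Mandelbrot set. Quantitative and higher dimensional versions are due to Favre and Rivera-Letelier \cite{FRL}, Favre and Gauthier \cite{FG}, and Gauthier, Okuyama and Vigny \cite{GOV}. Such statements cannot detect a single pair of close parameters.

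Arithmetic does give a lower bound. Apart from flexible Latt\`es maps, PCF conjugacy classes are algebraic points of bounded height \cite{BIJL}, and their degree is at most exponential in $n$. The inequalities of Liouville and Mahler \cite{Ma} then give a separation of the form $\exp(-C^n)$. We know of no better bound in the literature, even for the centers of the Mandelbrot set. In that case, the computations of Schleicher and Stoll \cite{SS} and of Mihalache and Vigneron \cite{MV} succeed with a far lower precision. The scaling laws at the tip of the Mandelbrot set \cite{EE,HFP} produce gaps of order $4^{-n}$, and the problem is to exclude smaller gaps everywhere else.

Our method is topological. We show that two PCF maps which are too close have the same combinatorics, and we conclude with Thurston's rigidity theorem. No expansion along the critical orbits and no lower bound on transversality is needed. Renormalizable and nearly neutral parameters are therefore covered as well.

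\medskip

Let $\Lambda$ be either the space $\Rat_d$ of rational maps of degree $d$ or the space $\Poly_d$ of monic centered polynomials of degree $d$, with any Riemannian distance. For $U\subset\Lambda$, we let
\[\delta_n(U):=\inf\dist(f,g),\]
where $f,g\in U$ are PCF maps with at most $n$ postcritical points each, which are not M\"obius conjugate and not both flexible Latt\`es maps. Write $\sigma$ for the spherical distance. The \emph{maximal Lyapunov exponent} of $f$ is
\[\chi(f):=\lim_{k\to\infty}\frac1k\log\max_{z\in\sph}\|Df^k(z)\|_\sigma .\]

\begin{Theorem}\label{tm:lower}
Let $f_0\in\Lambda$ and $L>e^{\chi(f_0)}$. There are a neighborhood $U$ of $f_0$ and $\kappa>0$ such that, for all $n\geq1$:
\begin{enumerate}
\item if $f\in U$ and $\Card\,P(f)\leq n$, then $\sigma(x,y)\geq\kappa L^{-n}$ for all distinct $x,y\in P(f)$;
\item $\delta_n(U)\geq\kappa L^{-2n}$.
\end{enumerate}
\end{Theorem}

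Call $f\in\Lambda$ a \emph{Misiurewicz map} if all its critical points, except $\infty$ when $\Lambda=\Poly_d$, eventually land on repelling cycles. Let $\mathcal S\subset\Lambda$ be the closure of the set of Misiurewicz maps which are not flexible Latt\`es maps. By Dujardin and Favre \cite{DF} and Buff and Epstein \cite{BuE}, this is the set of maps whose class lies in the support of the bifurcation measure. Theorem~\ref{tm:lower} is optimal at each of its points.

\begin{Theorem}\label{tm:upper}
Let $f_0\in\mathcal S$ and $1<L<e^{\chi(f_0)}$. For any neighborhood $U$ of $f_0$, we have $\delta_n(U)\leq L^{-2n}$ for all large $n$.
\end{Theorem}

For polynomials, we deduce a global statement.

\begin{Theorem}\label{tm:poly}
For every $d\geq2$, we have $\lim_{n\to\infty}\delta_n(\Poly_d)^{1/n}=d^{-4}$.
\end{Theorem}

In the quadratic family $p_c(z):=z^2+c$, two PCF parameters can thus be as close as $16^{-n+o(n)}$. Centers are better separated, and we obtain an exact asymptotic for them. By a \emph{center of period $n$} we mean a parameter $c$ for which $0$ has exact period $n$ under $p_c$.

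\begin{Theorem}\label{tm:centers}
Two distinct centers of periods at most $n$ are at distance greater than $4^{-n-2}$. The minimal distance between two centers of period $n$ is
\[\big(12\pi^2+o(1)\big)\,4^{-n}.\]
For large $n$, it is attained only by the two centers of period $n$ closest to $-2$.
\end{Theorem}

Section~\ref{sec:prelim} gathers the tools. In Section~\ref{sec:quad} we prove the first assertion of Theorem~\ref{tm:centers}, which shows the method in its simplest form. Part~\ref{part:rat} contains the proofs of Theorems~\ref{tm:lower}, \ref{tm:upper} and~\ref{tm:poly}. Part~\ref{part:centers} completes the proof of Theorem~\ref{tm:centers}.

\section{General preliminaries}\label{sec:prelim}

We write $A\lesssim B$ or $A=O(B)$ if $|A|\leq CB$, where $C$ depends only on data fixed at the start of the argument, and never on $n$.

\subsection{Thurston rigidity}

Two PCF branched coverings $f,g$ of the sphere are \emph{Thurston equivalent} if there are orientation preserving homeomorphisms $h_0,h_1$, isotopic relative to $P(f)$ and sending $P(f)$ onto $P(g)$, such that $h_0\circ f=g\circ h_1$. This holds for instance when $f$ and $g$ are joined by a path of degree two PCF coverings whose postcritical sets move by an isotopy. We rely on the following (see \cite{DH}).

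\begin{theorem}[Thurston]\label{tm:thurston}
Two PCF rational maps which are Thurston equivalent are M\"obius conjugate, unless both are flexible Latt\`es maps.
\end{theorem}

We also use the absence of Levy cycles, in the following form.

\begin{lemma}\label{lm:levy}
Let $G$ be an iterate of a PCF rational map $f$, and let $P:=P(f)$. Let $\Delta$ be a Jordan domain containing at least two points of $P$, with $\partial\Delta\cap P=\emptyset$. If $G$ maps a component $\Delta'$ of $G^{-1}(\Delta)$ injectively, then $\partial\Delta'$ is not homotopic to $\partial\Delta$ in $\sph\setminus P$.
\end{lemma}

\begin{proof}
Suppose that $\sph\setminus\Delta$ contains at most one point of $P$. Its preimage is then a disjoint union of closed disks, so $G^{-1}(\Delta)$ is connected. This contradicts $\deg G>1$.

Hence $\partial\Delta$ has at least two points of $P$ on each side, and it is homotopic to a closed hyperbolic geodesic of $\sph\setminus P$. This geodesic has a lift of degree one which is homotopic to $\partial\Delta'$. Since $G^{-1}(P)\supsetneq P$, the lift is strictly shorter in $\sph\setminus P$. So it lies in another homotopy class.
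\end{proof}

\subsection{The maximal Lyapunov exponent}

The limit defining $\chi(f)$ exists by submultiplicativity, and the area formula gives $\chi(f)\geq\frac12\log d$. The first statement below is due to Przytycki (see \cite{GPRR} and \cite{BaE}). The second is due to Eremenko and Levin \cite{EL}.

\begin{theorem}\label{tm:chi}
\begin{enumerate}
\item For every rational map $f$ of degree at least two, $\chi(f)$ is the supremum of $\frac1p\log|\lambda|$ over all cycles of $f$, where $p$ is the period and $\lambda$ the multiplier.
\item If $f$ is a polynomial of degree $d$ with connected Julia set, every cycle of period $p$ has $|\lambda|\leq d^{2p}$.
\end{enumerate}
\end{theorem}

\subsection{Uniform local estimates}

Let $U\subset\Rat_d$ be relatively compact. Given $f\in U$ and $x\in\sph$, rotate the sphere in the source and in the target so as to send $x$ and $f(x)$ to $0$. We call the resulting map $F$ a \emph{local expression} of $f$ at $x$.

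\begin{lemma}\label{lm:local}
There is $a>0$ such that the following holds for all $f\in U$ and $x\in\sph$, with constants depending only on $U$.
\begin{enumerate}
\item $\|Df(x)\|_\sigma\lesssim\sigma(x,\Crit f)$.
\item If $0<R\leq1$ and $\sigma(x,\Crit f)\geq R$, then $F$ is injective on $\{|w|\leq aR\}$ and satisfies there $F(w)=F'(0)w\,(1+O(|w|/R))$.
\item If $0<\sigma(x,y)\leq a$ and $f(x)=f(y)$, then $f$ has a critical value $v\neq f(x)$ with $\sigma(v,f(x))\lesssim\sigma(x,y)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The maps $F$ form a relatively compact family in $\Rat_d$. On a fixed disk around $0$ they are thus uniformly bounded, together with their first two derivatives. This gives (1).

Write $F=A/B$ in lowest terms and $F'=W/B^2$. The roots of $W$ are critical points of $F$, and the roots of $B$ stay away from $0$. Hence $F''/F'=W'/W-2B'/B=O(1/R)$ for $|w|\leq aR$. Integrating gives $F'(w)=F'(0)(1+O(|w|/R))$, and (2) follows if $a$ is small.

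For (3), the map $F$ vanishes at $0$ and at a point $w_0\neq0$ with $\varepsilon:=|w_0|\lesssim\sigma(x,y)$. Let $K:=4d$. Since $F$ has at most $d$ zeros, there is $0\leq j\leq d$ such that $F$ has no zero in $\{\varepsilon K^{2j}<|w|<\varepsilon K^{2j+2}\}$. Let $D$ be the disk of center $0$ and radius $\varepsilon K^{2j+1}$, and let $\nu\geq2$ be the number of zeros of $F$ in $D$. Expanding $F'/F$ in partial fractions, we get
\[\Big|\frac{wF'(w)}{F(w)}-\nu\Big|\leq\frac d{K-1}+O(\varepsilon)<1\qquad\text{on }\partial D.\]
So $wF'/F$ has as many zeros as poles in $D$. It has a pole at $w_0$ and does not vanish at $0$. Hence there is $\zeta\in D$ with $F'(\zeta)=0$ and $F(\zeta)\neq0$. Finally $|F'|\lesssim\varepsilon$ on $D$, so that $|F(\zeta)|\lesssim\varepsilon^2$.
\end{proof}

\section{In the quadratic family}\label{sec:quad}

Set $Q_k(c):=p_c^k(0)$. We show that a definite disk around each center contains no other center of smaller or equal period.

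\subsection{A uniqueness criterion}

The regions in the next lemma are known in computer graphics as atom domains.

\begin{lemma}\label{lm:atom}
Let $n\geq2$. Each connected component of the open set
\[\{t\in\C\,;\ |Q_n(t)|<|Q_k(t)|\ \text{ for all }1\leq k<n\}\]
contains at most one zero of $Q_n$.
\end{lemma}

\begin{proof}
Two zeros $c,c'$ in one component are centers of period $n$. Join them by a path in this component which avoids the finitely many $t$ with $Q_i(t)=Q_j(t)$ for some $1\leq i<j<n$. For $t$ on the path, choose a homeomorphism $\tau_t$ which sends $Q_n(t)$ to $0$ and is the identity outside the disk $\{|z|<\min_{1\leq k<n}|Q_k(t)|\}$. We take $\tau_t$ continuous in $t$ and equal to the identity when $Q_n(t)=0$.

The covering $\tau_t\circ p_t$ has the critical cycle $0,Q_1(t),\ldots,Q_{n-1}(t)$, and these points are distinct. So $p_c$ and $p_{c'}$ are Thurston equivalent, and $c=c'$ by Theorem~\ref{tm:thurston}.
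\end{proof}

\subsection{Separation of centers}

Fix a center $c$ of period $n\geq2$ and write $z_k:=Q_k(c)$. Fix $L\in[3,4]$ such that $2|z_k|\leq L$ for all $k$. The value $L=4$ is always allowed.

\begin{lemma}\label{lm:shadow}
If $|t-c|\leq\eta$, $|\zeta-z_i|\leq\varepsilon$ and $L^r(\varepsilon+\eta)\leq1$, then
\[|p_t^r(\zeta)-z_{i+r}|\leq2L^r(\varepsilon+\eta).\]
\end{lemma}

\begin{proof}
The errors $E_j:=|p_t^j(\zeta)-z_{i+j}|$ satisfy $E_{j+1}\leq(L+E_j)E_j+\eta$. Hence $E_j\leq L^j(\varepsilon+\eta)\prod_{l<j}(1+E_l/L)$. If $E_l\leq2L^{l-r}$ for all $l<j$, where $j\leq r$, the product is at most $e^{1/3}<2$. We conclude by induction on $j$.
\end{proof}

Since $z_{k+1}-z_1=z_k^2$ and $|z_i+z_j|\leq L$ for all $i,j$, we also have
\begin{equation}\label{eq:follow}
|z_{k+r}-z_r|\leq L^{r-1}|z_k|^2\qquad(r\geq1).
\end{equation}
The first inequality below is a version of Przytycki's lemma on critical returns \cite{Pr}.

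\begin{lemma}\label{lm:returns}
For $1\leq k<n$, we have $|z_k|\geq\frac14L^{-k}$ and $|z_k|\geq\frac12L^{k-n}$.
\end{lemma}

\begin{proof}
Suppose that $|z_k|<\frac14L^{-k}$. If $|\zeta|\leq2|z_k|$, then $|p_c(\zeta)-z_1|\leq4|z_k|^2$, and Lemma~\ref{lm:shadow} gives $|p_c^k(\zeta)-z_k|\leq\frac23|z_k|$. By induction, $|z_{jk}-z_k|\leq\frac23|z_k|$ for all $j\geq1$. This is absurd for $j=n$, since $z_{nk}=0$ and $z_k\neq0$.

Now let $r:=n-k$. By \eqref{eq:follow} and the first inequality, $L^{r-1}|z_k|^2\geq|z_r|\geq\frac14L^{-r}$. This gives the second inequality.
\end{proof}

\begin{proposition}\label{prop:disk}
The disk $\{|t-c|\leq\frac1{16}L^{-n}\}$ contains no center of period at most $n$ other than $c$.
\end{proposition}

\begin{proof}
Let $\eta:=\frac1{16}L^{-n}$, and let $M_k$ be the maximum of $|Q_k-z_k|$ on the disk. Take $1\leq k<n$. Lemmas~\ref{lm:shadow} and~\ref{lm:returns} give $M_k\leq2L^k\eta\leq\frac14|z_k|$. Since $1\leq4L^k|z_k|$, we get
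\[M_{k+1}+\eta\leq(2|z_k|+M_k)M_k+2\eta\leq13L^k|z_k|\,\eta .\]
Thus $L^{n-k-1}(M_{k+1}+\eta)\leq\frac{13}{48}|z_k|<1$. By Lemma~\ref{lm:shadow} again, on the whole disk,
\[|Q_n|\leq\tfrac{13}{24}|z_k|<\tfrac34|z_k|\leq|Q_k| .\]
So $Q_k$ does not vanish there, and Lemma~\ref{lm:atom} shows that $Q_n$ vanishes only at $c$.
\end{proof}

Given two distinct centers, apply the proposition with $L=4$ to the one of larger period. This proves the first assertion of Theorem~\ref{tm:centers}.

\part{In the space of rational maps}\label{part:rat}

\section{Gaps in the postcritical set}\label{sec:gaps}

The inclusion $\Poly_d\to\Rat_d$ is locally Lipschitz, so it is enough to prove Theorem~\ref{tm:lower} for $\Lambda=\Rat_d$.

\subsection{An adapted distance}

Fix $L_0$ with $e^{\chi(f_0)}<L_0<L$, and $N\geq1$ with $\max\|Df_0^N\|_\sigma<L_0^N$. Let $U$ be a neighborhood of $f_0$ on which this inequality persists. We take $U$ convex and relatively compact in an affine chart of $\Rat_d$ given by the coefficients. For $f\in U$, let
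\[\varrho(x,y):=\sum_{k=0}^{N-1}L_0^{-k}\,\sigma(f^k(x),f^k(y)).\]
This distance satisfies $\sigma\leq\varrho\lesssim\sigma$ uniformly in $f\in U$, and
\begin{equation}\label{eq:lip}
\varrho(f(x),f(y))\leq L_0\,\varrho(x,y).
\end{equation}

\subsection{Invariant clusters}

The following implies the first item of Theorem~\ref{tm:lower}.

\begin{proposition}\label{prop:gaps}
Let $n$ be large enough and let $f\in U$ with $\Card\,P(f)\leq n$. Then distinct points $x,y\in P(f)$ satisfy $\varrho(x,y)>n^{-6}L_0^{-n}$.
\end{proposition}

As in the proof of Thurston's theorem \cite{DH} and in the spider algorithm \cite{HS}, we look for a scale at which the clusters of $P(f)$ are invariant. The sharp rate comes from the fact that the number of scales crossed and the number of remaining clusters add up to less than $n$.

\begin{proof}
Let $P:=P(f)$ and let $\delta$ be the minimal $\varrho$-distance between two points of $P$. Assume that $\delta\leq n^{-6}L_0^{-n}$.

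For $k\geq0$, let $\sim_k$ be the equivalence relation on $P$ generated by the pairs with $\varrho(x,y)\leq\delta L_0^k$, and let $N_k$ be its number of classes. The sequence $(N_k)$ is non-increasing and $N_0\leq n-1$. Let $k$ be the first index with $N_{k+1}=N_k$. Then $k+N_k\leq n-1$. We call the classes of $\sim_k$ \emph{clusters}. As $\sim_k$ and $\sim_{k+1}$ coincide, \eqref{eq:lip} shows that $f$ maps each cluster into a cluster. Each cluster has $\varrho$-diameter at most $s:=n\delta L_0^k$, and
\begin{equation}\label{eq:budget}
sL_0^{N_k}\leq n^{-5}.
\end{equation}

To each pair $(x,y)$ of distinct points in one cluster we associate a \emph{successor}. If $f(x)\neq f(y)$, it is $(f(x),f(y))$. Otherwise it is $(f(x),v)$, where $v\in P$ is given by Lemma~\ref{lm:local}(3). In the latter case,
\[\varrho(f(x),v)\lesssim s\,\varrho(x,y)\leq s^2,\]
so that $\varrho(f(x),v)\leq s/n=\delta L_0^k$ for large $n$. In both cases the successor is again a pair of distinct points in one cluster, and the $\varrho$-distance is multiplied by at most $L_0$.

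Starting with a pair at distance $\delta$, we obtain an infinite sequence of pairs. It eventually runs through a cycle of clusters $X_0,\ldots,X_{m-1}$, where $m\leq N_k$ and each $X_j$ has at least two points. Let $R:=n^4s$.

\smallskip
\emph{First case: some $X_j$ is within spherical distance $R$ of a critical point.} By Lemma~\ref{lm:local}(1), each step starting in $X_j$ multiplies the distance by $O(R)$. By \eqref{eq:budget}, a full turn around the cycle multiplies it by $O(RL_0^m)=O(1/n)$. For large $n$, the distances along the sequence therefore tend to $0$. This is impossible, since $P$ is finite.

\smallskip
\emph{Second case: every $X_j$ is at spherical distance more than $R$ from $\Crit f$.} By Lemma~\ref{lm:local}(2), the map $f$ is injective on each $X_j$, so $f^m$ permutes $X_0$. Pick distinct points $x,y\in X_0$. They are periodic, with a common period $q\leq n^2$.

For $0\leq j\leq q$, use a rotation of the sphere sending $f^j(x)$ to $0$ as a coordinate, with the same rotation for $j=0$ and $j=q$. Let $u_j$ be the coordinate of $f^j(y)$. Then $0<|u_j|\lesssim s$ and $u_q=u_0$. For $0<|w|\leq4|u_0|$, let $w_j$ be the coordinate of the $j$-th image of $w$. As long as $|w_j|\leq8|u_j|$, Lemma~\ref{lm:local}(2) gives
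\[\frac{w_{j+1}}{u_{j+1}}=\frac{w_j}{u_j}\,\big(1+O(n^{-4})\big).\]
Since $q\leq n^2$, this holds by induction for all $j<q$. Hence $G:=f^q$ is injective on $\{|w|\leq4|u_0|\}$, and satisfies there
\[G(w)=w\,\big(1+O(n^{-2})\big).\]

Choose $r\in[2|u_0|,3|u_0|]$ such that the annulus $\{\,\big||w|-r\big|<|u_0|/4n\}$ does not meet $P$. The disk $\Delta:=\{|w|<r\}$ contains $x$ and $y$. By Rouch\'e's theorem, $G^{-1}(\Delta)$ has a component $\Delta'$ inside $\{|w|<4|u_0|\}$. For large $n$, its boundary lies in the annulus and is homotopic there to $\partial\Delta$. This contradicts Lemma~\ref{lm:levy}.
\end{proof}

\section{Separation of parameters: Theorem~\ref{tm:lower}}

We keep the notation of Section~\ref{sec:gaps}. Let $f,g\in U$ have at most $n$ postcritical points each, and assume that $\eta:=\dist(f,g)$ satisfies $0<\eta<\kappa L^{-2n}$. By Theorem~\ref{tm:thurston}, it is enough to show that $f$ and $g$ are Thurston equivalent when $\kappa$ is small.

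\subsection{Matching the postcritical sets}

Let $(g_t)_{t\in[0,1]}$ be the segment from $f$ to $g$ in $U$. Each path $t\mapsto g_t(z)$ has spherical speed $O(\eta)$. The critical points of $g_t$ can be written as $\omega_1(t),\ldots,\omega_{2d-2}(t)$, where the $\omega_i$ are continuous, and analytic outside a finite set. They may move fast when they are close to each other, but the critical values $v_i(t):=g_t(\omega_i(t))$ do not. Indeed $v_i'(t)=(\partial_tg_t)(\omega_i(t))$, so $v_i$ has speed $O(\eta)$.

Together with \eqref{eq:lip}, this gives $\varepsilon>0$ with $\varepsilon\lesssim L_0^n\eta$ such that
\[\sigma(g_t(z),f(z))\leq\varepsilon,\qquad\sigma(v_i(t),v_i(0))\leq\varepsilon,\qquad\sigma\big(f^k(v_i(0)),g^k(v_i(1))\big)\leq\varepsilon\]
for all $z,t,i$ and all $0\leq k\leq n$. Let $\delta$ be the smaller of the minimal spherical distances in $P(f)$ and in $P(g)$. By Proposition~\ref{prop:gaps},
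\[\varepsilon/\delta\lesssim n^6L_0^{2n}\eta\lesssim\kappa .\]
So we may assume that $\varepsilon/\delta$ is as small as we wish, independently of $n$.

Every point of $P(f)$ has the form $f^k(v_i(0))$ with $k<n$, and likewise for $g$. Sending each point of $P(f)$ to the nearest point of $P(g)$ therefore defines a bijection $\phi:P(f)\to P(g)$. It satisfies $\sigma(x,\phi(x))\leq\varepsilon$ and $\phi\circ f=g\circ\phi$.

\subsection{Building the equivalence}

For $x\in P(f)$, let $B_x\subset D_x$ be the open spherical disks of center $x$ and radii $2\varepsilon$ and $C\varepsilon$. Here $C>2$ depends only on $U$ and is chosen so that
\[g_t(\overline{B_y})\subset D_{f(y)}\qquad\text{for all }y\in P(f)\text{ and }t\in[0,1].\]
For small $\kappa$, the disks $D_x$ have disjoint closures. Each of them meets $P(f)$ only at $x$ and meets $P(g)$ only at $\phi(x)$. Let $h_0$ be a homeomorphism supported in $\bigcup B_x$ which extends $\phi$.

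The surface $\Omega:=\sph\setminus\bigcup D_x$ contains no critical value of any $g_t$. So there is a smooth isotopy $k_t:f^{-1}(\Omega)\to g_t^{-1}(\Omega)$ with $k_0=\mathrm{id}$ and $g_t\circ k_t=f$. The surfaces $g_t^{-1}(\Omega)$ avoid all the disks $\overline{B_y}$. Hence $k_t$ extends to an isotopy $K_t$ of the sphere, starting from the identity and fixing these disks pointwise.

Let $V$ be a component of $f^{-1}(D_x)$. Then $K_1(V)$ is a component of $g^{-1}(D_x)$. Both are Jordan domains. The maps $h_0\circ f:V\to D_x$ and $g:K_1(V)\to D_x$ are branched at most over $\phi(x)$, and $k_1$ identifies them on the boundary. Therefore $k_1$ extends to a homeomorphism $h_1$ of the sphere with
\[g\circ h_1=h_0\circ f .\]

The domain $V$ contains a single $f$-preimage of $x$, hence at most one point $y$ of $P(f)$. If there is such a point, then $\phi(y)\in B_y\subset K_1(V)$. So $\phi(y)$ is the only $g$-preimage of $\phi(x)$ in $K_1(V)$, and $h_1(y)=\phi(y)$.

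It follows that $h_1$ and $h_0\circ K_1$ agree on $f^{-1}(\Omega)\cup P(f)$. By the Alexander trick in each $V$, they are isotopic relative to $P(f)$. Finally, $h_0\circ K_t$ is an isotopy from $h_0$ to $h_0\circ K_1$ relative to $P(f)$. Thus $f$ and $g$ are Thurston equivalent, and Theorem~\ref{tm:lower} is proved.\qed

\section{Close pairs in the support of the bifurcation measure}

\subsection{Freeing one critical point}

Critical points are counted with multiplicity, and we ignore $\infty$ when $\Lambda=\Poly_d$. The next lemma is standard.

\begin{lemma}\label{lm:free}
Let $g\in\Lambda$ be a Misiurewicz map which is not a flexible Latt\`es map, and let $\omega$ be one of its critical points. There is a holomorphic family $(g_t)_{|t|<1}$ in $\Lambda$ with marked critical points and $g_0=g$, such that:
\begin{itemize}
\item the critical points other than $\omega(t)$ are persistently preperiodic;
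\item the sequence of maps $t\mapsto g_t^k(\omega(t))$ is not normal at $0$.
\end{itemize}
\end{lemma}

\begin{proof}
We work in the finite branched cover of $\Lambda$ where the critical points are marked. Impose on each critical point other than $\omega$ the preperiodicity relation that it satisfies for $g$. This defines an analytic set of dimension at least $4$ if $\Lambda=\Rat_d$, and at least $1$ if $\Lambda=\Poly_d$. Add the relation $g^{b+q}(\omega)=g^b(\omega)$ satisfied by $\omega$. By Theorem~\ref{tm:lower}, only conjugates of $g$ remain near $g$, and these form a set of dimension $3$, respectively $0$. So some holomorphic disk through $g$ preserves all relations except the last.

Let $a(t)$ be the continuation of the repelling periodic point $g^b(\omega)$. The function $g_t^b(\omega(t))-a(t)$ vanishes to some finite order $e$ at $0$. The $e$-th derivative at $0$ of $g_t^{b+qj}(\omega(t))-a(t)$ then tends to infinity with $j$, which excludes normality.
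\end{proof}

\subsection{Proof of Theorem~\ref{tm:upper}}

The critical orbit will stay near a strongly repelling cycle for almost $n$ steps, and then come back to it. We close this orbit up in two different ways. The rescaling is the usual one near a Misiurewicz parameter, as in \cite{EE,Mc}.

By Theorem~\ref{tm:chi}(1), there are $L_1>L$ and a cycle $\mathcal O$ of $f_0$, of period $p$, whose multiplier has modulus greater than $L_1^p$. After shrinking $U$, the cycle and this inequality persist on $U$.

Pick a Misiurewicz map $g\in U$ outside the closed set of flexible Latt\`es maps. By Lemma~\ref{lm:free} and Montel's theorem, a small perturbation makes any given critical point land on a repelling cycle other than $\mathcal O$, while the other critical relations persist. Treating the critical points in turn, we may assume that $P(g)\cap\mathcal O=\emptyset$.

Apply Lemma~\ref{lm:free} once more to get a family $(g_t)$, which we restrict so that it lies in $U$. Let $x(t)$ be a point of $\mathcal O$ and $\lambda(t)$ its multiplier. Let $\psi_t:\C\to\sph$ be a Poincar\'e function depending holomorphically on $t$, so that
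\[\psi_t(0)=x(t),\qquad\psi_t(\lambda(t)w)=g_t^p(\psi_t(w)).\]
The image of $\psi_0$ contains the Julia set, hence a $g^p$-preimage of $x(0)$ other than $x(0)$. So the equation $\psi_0(w)=x(0)$ has a nonzero solution. This solution is simple, because the critical values of $\psi_0$ lie in $P(g)$. For small $t$, the equation $\psi_t(w)=x(t)$ thus still has a simple nonzero solution.

Next we make $\omega$ land transversally on $\mathcal O$. Choose $l$ with $d^l\geq5$ and five distinct points $a_1,\ldots,a_5$ of $g^{-l}(x(0))$. They are not critical for $g^l$, so they move holomorphically. By Zalcman's lemma \cite{Za}, suitable rescalings near $0$ of the maps $t\mapsto g_t^k(\omega(t))$ converge to a non-constant meromorphic function on $\C$. By Nevanlinna's theorem on totally ramified values, this function takes one of the values $a_i(0)$ simply. Hurwitz's theorem then gives $k$ and a small $t_0$ at which $g_t^k(\omega(t))-a_i(t)$ has a simple zero. With $K:=k+l$, the equation
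\[g_t^K(\omega(t))=\psi_t(u)\]
defines a local coordinate $u=u(t)$ vanishing at $t_0$. We use $u$ as the parameter from now on, and let $\lambda_0$ be the multiplier at $u=0$.

The simple solution found above gives a holomorphic germ $\Theta$ with
\[\psi_u(\Theta(u,w))=\psi_u(w),\qquad w_*:=\Theta(0,0)\neq0 .\]
For large $N$, consider the two equations
\[(E_0)\quad\lambda(u)^Nu=\Theta(u,0),\qquad\qquad(E_1)\quad\lambda(u)^Nu=\Theta(u,u).\]
Put $u=\lambda_0^{-N}w$ and $H_N(w):=\lambda(u)^Nu-\Theta(u,0)$. Then $H_N(w)\to w-w_*$ locally uniformly. The equations read $H_N(w)=0$ and $H_N(w)=\Theta(u,u)-\Theta(u,0)$, where the last term is $O(|\lambda_0|^{-N})$. They thus have solutions $w_0,w_1$ tending to $w_*$, with $|w_0-w_1|\lesssim|\lambda_0|^{-N}$. The corresponding parameters $u_0,u_1$ satisfy
\[\dist(g_{u_0},g_{u_1})\lesssim|u_0-u_1|\lesssim|\lambda_0|^{-2N}\leq L_1^{-2pN}.\]

At $u_0$, the $(K+pN)$-th image of $\omega$ is $x$. At $u_1$, it is equal to the $K$-th image of $\omega$. So both maps are PCF, with at most $pN+O(1)$ postcritical points. The cycles in $P(g_{u_0})$ have bounded periods. On the other hand, $P(g_{u_1})$ contains the periodic point $\psi_{u_1}(u_1)$. This point differs from the repelling point $x$ and tends to it, so its period tends to infinity with $N$. For large $N$, the two maps are therefore not conjugate, and $g_{u_1}$ is not a Latt\`es map. Hence $\delta_n(U)\lesssim L_1^{-2n}$ for all large $n$.\qed

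\subsection{Polynomials: Theorem~\ref{tm:poly}}

All PCF polynomials lie in the connectedness locus, which is compact in $\Poly_d$. On this set, $\chi\leq2\log d$ by Theorem~\ref{tm:chi}. Given $L>d^2$, cover it by finitely many of the neighborhoods given by Theorem~\ref{tm:lower}. Two sufficiently close PCF polynomials lie in a common one, so $\delta_n(\Poly_d)\gtrsim L^{-2n}$.

Conversely, let $T\in\Poly_d$ be the Chebyshev polynomial, defined by $T(z+1/z)=z^d+z^{-d}$. It is a Misiurewicz map, and it fixes $2$ with multiplier $d^2$. Theorem~\ref{tm:upper} at $f_0=T$ gives $\delta_n(\Poly_d)\leq L^{-2n}$ for any $1<L<d^2$ and all large $n$.\qed

\part{The closest centers of the Mandelbrot set}\label{part:centers}

\section{Centers near the tip}

We return to the notation of Section~\ref{sec:quad}. The following scaling law is classical (see \cite{EE,HFP}).

\begin{lemma}\label{lm:tip}
As $c\to-2$, we have $Q_l(c)=2\cos\sqrt{4^l(c+2)/6}+o(1)$, uniformly over the $l\geq2$ for which $4^l|c+2|$ is below a given bound.
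\end{lemma}

\begin{proof}
Let $\beta$ be the fixed point of $p_c$ near $2$, with multiplier $\lambda=4+O(c+2)$. Let $\psi_c$ be the Poincar\'e function at $\beta$ with $\psi_c'(0)=1$. Then $\psi_c(w)\to2\cos\sqrt{-w}$ locally uniformly. We have $\beta=2-\frac13(c+2)+O((c+2)^2)$ and $Q_2(c)=2-3(c+2)+(c+2)^2$. Hence $Q_l(c)=\psi_c(\lambda^{l-2}w_c)$, with $w_c\sim-\frac83(c+2)$. The lemma follows.
\end{proof}

The main point is that close pairs of centers only occur in the range of this law.

\begin{proposition}\label{prop:tip}
For every $A>0$ there is $B>0$ with the following property. If $c\neq c'$ are centers of period $n$ with $|c-c'|\leq A4^{-n}$, then $|c+2|\leq B4^{-n}$.
\end{proposition}

\begin{proof}[End of the proof of Theorem~\ref{tm:centers}]
By Lemma~\ref{lm:tip}, the functions $\tau\mapsto Q_n(-2+4^{-n}\tau)$ converge locally uniformly to $2\cos\sqrt{\tau/6}$. The zeros of the limit are simple, and they are the points
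\[\tau_j=\tfrac32\pi^2(2j-1)^2,\qquad j\geq1.\]
By Hurwitz's theorem, exactly one zero of $Q_n$ tends to each $\tau_j$ in this coordinate, and the other zeros leave every bounded set. For large $n$, the zero tending to $\tau_j$ is a center of period $n$, since $Q_l$ is close to $\pm2$ there for $1\leq l\leq n/2$. The smallest distance between two of the $\tau_j$ is $\tau_2-\tau_1=12\pi^2$, and all other distances are at least $24\pi^2$. We conclude by Proposition~\ref{prop:tip} with $A=13\pi^2$.
\end{proof}

\section{Locating close pairs: Proposition~\ref{prop:tip}}

Assume that the proposition fails. There is then a sequence of pairs $c\neq c'$ of centers of period $n\to\infty$, with
\[|c-c'|\leq A4^{-n}\qquad\text{and}\qquad4^n|c+2|\to\infty .\]
All limits are taken along this sequence, and we pass to subsequences freely. We write $z_l:=Q_l(c)$.

\subsection{Preliminary estimates}

First, $c\to-2$. Indeed, a bounded orbit of $p_c$ satisfies $|z|\leq\frac12+\sqrt{\frac14+|c|}$, and $-2$ is the only point of the Mandelbrot set with $|c|\geq2$. If $c$ stayed away from $-2$, Proposition~\ref{prop:disk} would apply with a fixed $L<4$, contradicting $|c-c'|\leq A4^{-n}$. From now on we use Section~\ref{sec:quad} with $L=4$.

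Define $m$ by $1\leq4^m|c+2|<4$. Then $m\to\infty$ and $n-m\to\infty$. We may assume that $4^m(c+2)/6\to\theta^2$, with $0<|\theta|<1$. By Lemma~\ref{lm:tip}, we have $z_{m+s}\to2\cos(2^s\theta)$ for each fixed $s$. As $|z_{m+s}|\leq2$, the number $\theta$ is real. We record three facts, in which $l,l'\geq1$ denote sequences of indices.
\begin{itemize}
\item[(a)] If $z_l\to0$, then $l\geq m-O(1)$. This follows from Lemma~\ref{lm:tip}.
\item[(b)] If $z_l\to0$, $z_{l'}\to0$ and $l<l'$, then $l'-l\to\infty$. Indeed, $z_{l+s}\to\pm2$ for each fixed $s\geq1$.
\item[(c)] For fixed $S$, the product $\prod_{s=0}^{S-1}\frac12|z_{m+s}|$ tends to $\dfrac{|\sin(2^S\theta)|}{2^S|\sin\theta|}\lesssim2^{-S}$.
\end{itemize}

Let $M_l$ be the maximum of $|Q_l-z_l|$ on the disk $\{|t-c|\leq A4^{-n}\}$. It satisfies $M_1=A4^{-n}$ and $M_{l+1}\leq(2|z_l|+M_l)M_l+M_1$. We use Lemma~\ref{lm:shadow} as long as $A4^{l-n}\leq1$, and this recursion for the boundedly many remaining steps. This gives
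\[M_l\lesssim4^{l-n}\qquad(1\leq l\leq n).\]
Set $a_l:=\frac12|z_l|\leq1$ and $b_l:=a_l+\frac14M_l$. Since $\sum_{l\leq n}M_l\lesssim1$, any product of $b_l$'s with distinct indices $l<n$ is $O(1)$. Unrolling the recursion gives
\begin{equation}\label{eq:unroll}
4^{n-j}M_j\leq A\sum_{i=1}^j4^{-i}\prod_{l=i}^{j-1}b_l\qquad(1\leq j\leq n).
\end{equation}

\subsection{Period doubling}

One configuration needs a separate argument.

\begin{lemma}\label{lm:doubling}
There is no subsequence along which $n=2k$ and $|z_k|\lesssim4^{-k}$.
\end{lemma}

\begin{proof}
Suppose there is one. By Lemma~\ref{lm:shadow}, the function $\Phi(t,\zeta):=p_t^{k-1}(\zeta)$ is bounded for $|t-c|,|\zeta-c|\leq4^{-k}$. On the bidisk of half that size, its first derivatives are $O(4^k)$ and its second derivatives are $O(16^k)$. Note that $Q_k(t)=\Phi(t,t)$ and $Q_n(t)=\Phi(t,t+Q_k(t)^2)$.

The segment $I:=[c,c']$ has length $O(16^{-k})$, so $Q_k=O(4^{-k})$ on $I$. With $D:=\partial_\zeta\Phi(c,c)$, Taylor's formula gives
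\[Q_n=Q_k\big(1+DQ_k+O(4^{-k})\big)\qquad\text{on }I.\]
At the endpoints of $I$ we have $Q_n=0$ and $Q_k\neq0$, so $1+DQ_k=O(4^{-k})$ there. This bound extends to all of $I$, because $Q_k$ differs from its affine interpolation by $O(16^{-k})$ and $D=O(4^k)$. Hence $Q_k\neq0$ and $|Q_n|<|Q_k|$ on $I$.

Next, $\min_{1\leq i<k}4^k|z_i|\to\infty$. Otherwise Lemma~\ref{lm:returns} would give indices $i<k$ with $z_i\to0$ and $k-i$ bounded, contradicting (b). By Lemma~\ref{lm:shadow}, both $Q_i$ and $Q_{k+i}$ are within $O(4^{-k})$ of $z_i$ on $I$, for $1\leq i<k$. So $|Q_n|<|Q_j|$ on $I$ for all $1\leq j<n$. Lemma~\ref{lm:atom} now gives $c=c'$, a contradiction.
\end{proof}

\begin{lemma}\label{lm:relative}
We have $\max_{1\leq j<n}M_j/|z_j|\to0$.
\end{lemma}

\begin{proof}
Suppose that $M_j\gtrsim|z_j|$ for some sequence of indices $j<n$. Then $4^{n-j}M_j\gtrsim1$ by Lemma~\ref{lm:returns}.

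If $j-m\to\infty$, the right-hand side of \eqref{eq:unroll} tends to $0$. Indeed, the terms with $i>m$ add up to $O(4^{-m})$. For any fixed $S$, the other terms contain the factor $b_m\cdots b_{m+S-1}$, whose limit is $O(2^{-S})$ by (c). Therefore $j\leq m+O(1)$, and $r:=n-j\to\infty$.

Now $|z_j|\lesssim M_j\lesssim4^{-r}$, so $r\leq j+O(1)$ by Lemma~\ref{lm:returns}. By \eqref{eq:follow}, we also have $|z_r|\leq4^{r-1}|z_j|^2\to0$, so $r\geq m-O(1)\geq j-O(1)$ by (a). Then (b) forces $r=j$, which contradicts Lemma~\ref{lm:doubling}.
\end{proof}

\subsection{The closest return}

Let $k$ minimize $|z_k|$ over $1\leq k<n$. We have $|z_k|\leq|z_m|\to2\cos\theta<2$, whereas $|z_l|\to2$ for each fixed $l\geq1$. Hence $k\to\infty$. We claim that, along a subsequence, one of the following holds:
\begin{equation}\label{eq:alt}
4^k|z_k|\to\infty,\qquad\text{or}\qquad 2k<n\ \text{ and }\ z_{2k}\to0 .
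\end{equation}
Suppose indeed that $|z_k|\lesssim4^{-k}$. Then $z_{2k}\to0$ by \eqref{eq:follow}, and $2k\neq n$ by Lemma~\ref{lm:doubling}. If $2k>n$, then $r:=n-k<k$ satisfies $4^{-r}\lesssim|z_r|\lesssim4^{r-2k}$. So $z_r\to0$ and $k-r$ is bounded, contradicting (b). This proves the claim.

We now distinguish two cases according to the size of
\[\Pi^*:=\prod_{1\leq l<n,\ l\neq k}a_l .\]

\emph{First case: $\Pi^*\to0$.} We show that $M_n=o(|z_k|)$. If $a_l\geq\frac12$, then $b_l\leq a_l(1+M_l/2)$. If $a_l<\frac12$, then $b_l\leq\sqrt{a_l}$ for large $n$, by Lemma~\ref{lm:relative}. Hence $\prod_{l\neq k}b_l\lesssim\sqrt{\Pi^*}\to0$.

Consider \eqref{eq:unroll} with $j=n$. Each term with $i\leq k$ contains the factor $b_k\lesssim|z_k|$. The product of its other $b_l$'s is bounded, and it tends to $0$ for fixed $i$, since $b_1,\ldots,b_{i-1}\to1$. By dominated convergence, these terms add up to $o(|z_k|)$.

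The terms with $i>k$ add up to $O(4^{-k})$, which is $o(|z_k|)$ under the first alternative of \eqref{eq:alt}. Under the second alternative, those with $i\leq2k$ contain the factor $b_{2k}\to0$, and the others add up to $O(16^{-k})$. Their total is then $o(4^{-k})$, which is $o(|z_k|)$ by Lemma~\ref{lm:returns}.

Thus $M_n=o(|z_k|)$. With Lemma~\ref{lm:relative}, we get $|Q_n|<\frac12|z_j|<|Q_j|$ on $[c,c']$ for all $1\leq j<n$. Lemma~\ref{lm:atom} gives $c=c'$, a contradiction.

\smallskip
\emph{Second case: $\Pi^*\gtrsim1$.} The second alternative of \eqref{eq:alt} is now excluded, so $4^k|z_k|\to\infty$. Let $z_l':=Q_l(c')$ and $\Pi_j:=\prod_{l=1}^j(z_l+z_l')$, with $\Pi_0=1$. We have $|z_l+z'_l|\geq4a_l-M_l$, and $a_l\geq\Pi^*$ for $l\neq k$. Lemma~\ref{lm:relative} and the bound $\sum M_l\lesssim1$ then give
\[|\Pi_j|\gtrsim4^j\quad(j<k),\qquad\qquad|\Pi_j|\gtrsim4^j|z_k|\quad(k\leq j<n).\]
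Since $z_{l+1}'-z_{l+1}=(z_l+z_l')(z_l'-z_l)+c'-c$, we have
\[0=z_n'-z_n=(c'-c)\,\Pi_{n-1}\sum_{j=0}^{n-1}\frac1{\Pi_j}.\]
So the last sum vanishes. Its terms with $j\geq k$ add up to $O(4^{-k}/|z_k|)$, which tends to $0$. For fixed $j\geq1$, we have $\Pi_j\to-4^j$. By dominated convergence, the sum tends to $1-\sum_{j\geq1}4^{-j}=\frac23$. This contradiction proves Proposition~\ref{prop:tip}.\qed

\medskip

We end with two points which our results do not settle.

\begin{question}\rm
Theorem~\ref{tm:poly} gives only the exponential rate of $\delta_n(\Poly_d)$. What is the order of magnitude of $d^{4n}\delta_n(\Poly_d)$?
\end{question}

\begin{question}\rm
Theorem~\ref{tm:lower} is local, and $\chi$ is unbounded on $\Rat_d$. How close can two PCF classes be when they are allowed to approach the boundary of the moduli space?
\end{question}

\end{document}
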